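\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{dfn}{Definition}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ur}{\operatorname{ur}}
\newcommand{\Av}{\operatorname*{\mathbb{E}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bFp}{\bar{\mathbb{F}}_p}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
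\newcommand{\wt}{\widetilde}
\newcommand{\LL}[1]{{}^L\!#1}

\begin{document}

\title{The topological Breuil--M\'ezard conjecture for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the reduced Emerton--Gee stack of any connected reductive group over any $p$-adic field is equidimensional of the expected dimension, and we list its irreducible components. Bad primes, wild ramification and the field $\Q_2$ are all allowed.

The proof counts Langlands parameters over finite fields. It rests on a sharp estimate for the character degrees of unipotent radicals.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Fix a prime $p$, an extension $F/\Q_p$ of finite degree $d$ with absolute Galois group $\Gamma=\Gamma_F$, and a connected reductive $F$-group $G$. Write $\LL G=\wh G\rtimes\Gal(K/F)$ for its $L$-group, $\wh T\subset\wh B$ for the pinned Borel pair, and $\cX_{\LL G}$ for the \emph{reduced} Emerton--Gee stack over $\bFp$. We make no assumption on $p$, $F$ or $G$.

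\begin{thm}[Theorem \ref{thm:equi}]\label{thm:A}
The stack $\cX_{\LL G}$ is of finite type, and each of its irreducible components has dimension
$$[F:\Q_p]\dim\wh G/\wh B.$$
\end{thm}

To list the components, let $\Delta$ be the set of simple roots of $\wh G$ and let $\Delta_F=\Delta/\Gamma$. For $a\in\Delta_F$ choose $\alpha\in a$, and let $F_a$ be the fixed field of its stabilizer. A class $\tau\in H^1(\Gamma,\wh T(\bFp))$ gives characters $\tau_a=\alpha\circ\tau$ of $\Gamma_{F_a}$. Put
$$J(\tau)=\{a\in\Delta_F:\tau_a=\omega\},$$
where $\omega$ is the mod $p$ cyclotomic character. A parameter with values in $\LL B$ has a toral part $\tau$, and an extension class in $H^1(\Gamma_{F_a},\tau_a)$ for each $a$. It is \emph{maximally nonsplit} if none of these classes is zero.

\begin{dfn}\label{dfn:label}
For $J\subset\Delta_F$, let $Z_J$ be the largest subtorus of $\wh T^\Gamma$ on which the roots in all $a\in J$ are trivial. It acts by unramified twist on $\{\tau:J\subset J(\tau)\}$. A \emph{label} is a pair $(J,C)$, where $J\subset\Delta_F$ and $C$ is an orbit of this action.
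\end{dfn}

\begin{thm}[Theorems \ref{thm:top} and \ref{thm:equi}]\label{thm:B}
The irreducible components of $\cX_{\LL G}$ are in bijection with the labels. The component labelled $(J,C)$ is the only one having a dense open substack whose $\bFp$-points are maximally nonsplit, with toral part $\tau\in C$ and $J(\tau)=J$.
\end{thm}

\begin{cor}[Corollary \ref{cor:serre}]
If $G$ is unramified with simply connected derived group, the components are in bijection with the Serre weights of $G$. If $G$ is semisimple and simply connected, however ramified, there are $\prod_{a\in\Delta_F}\#k_{F_a}$ components, where $k_{F_a}$ is the residue field of $F_a$.
\end{cor}

For instance, the stack for $E_8$ over $\Q_2$ has $256$ components, each of dimension $120$.

For $\GL_n$ these results are due to Emerton and Gee \cite{EG23}. Lin \cite{L23} conjectured equidimensionality, together with a group-theoretic list of components, for tame groups, and asked what happens for wild ones. In \cite{L25} he determined the dimension and the top-dimensional components for unitary groups and for symplectic and orthogonal similitude groups when $p\ne2$. The companion paper \cite{L25A} constructs de Rham lifts in those cases. More recently, \cite[Proposition 14.2]{L26} gives equidimensionality and the components for $\wh G$-valued representations when $d\ge\dim\wh G/\wh B+2$, and for $F_4$ when $F\neq\Q_p$.

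The arguments of \cite{EG23} and \cite{L25} go by induction along maximal parabolics whose unipotent radical is abelian or of class two. In the second case one has to bound the zero locus of a cup product. For a general group the obstruction equations have higher degree, and we do not solve them. We count their solutions over $\F_q$ instead. By local duality, the count is a sum over irreducible complex characters $\theta$ of the finite unipotent radical, with weights $\theta(1)^{-d}$. The upper bound for the dimension then comes down to the estimate
$$\sum_{[\theta]}\theta(1)^{-d}=O(1)\qquad(q\to\infty),$$
where $[\theta]$ runs over the Galois-stable orbits of the Levi subgroup. The critical case is $F=\Q_p$. There the cyclotomic character takes the value $-1$, so the relevant characters are real up to an automorphism and can be detected by counting square roots. A closer study of the characters that contribute to leading order gives the top-dimensional components. Finally, as in \cite{EG23}, the dimension bound produces lifts to characteristic zero, and these rule out smaller components.

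\section{A guiding example}

This section is not used later. Take $F=\Q_p$ with $p\ge5$, and let $\wh G$ be adjoint of type $D_4$ with trivial Galois action, so that $\dim\wh G/\wh B=12$. Let $\wh P=\wh U_P\rtimes\wh M$ be the parabolic whose Levi has the trivalent node as its only simple root; then $\dim\wh M=6$. Let $\lambda$ be the sum of the three other fundamental coweights. Its weights on $\Lie\wh U_P$ are $1,2,3$, with multiplicities $6,3,2$.

Consider the $\wh P$-valued parameters with Levi part $\lambda\circ\omega$. Only the weight $1$ layer has nonzero $H^2$, so there are no obstructions, and these parameters form a family of dimension $11+6-6=11$. Each of them fixes every point of the line $\wh P/\wh B$. We obtain a family of $\wh B$-valued parameters of the full dimension $12$, none of which is maximally nonsplit. The map to $\cX_{\LL G}$ contracts it.

The same phenomenon is visible on characters. Inducing generic linear characters from $\wh U_P(\F_q)$ to the Sylow $p$-subgroup gives about $q^5$ irreducible characters of degree $q$. They form about $q$ orbits under $\wh T(\F_q)$. Thus the exponent $1$ in the estimate above cannot be lowered, and nonlinear characters do contribute to leading order. We shall show that all such contributions come from contracted families.

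\section{Emerton--Gee stacks and point counts}\label{sec:stacks}

\subsection{Notation}
Put $N=\dim\wh G/\wh B$. Parabolics $\wh P=\wh U_P\rtimes\wh M$ are standard and $\Gamma$-stable, and $\wh U=\wh U_B$. We write $G_q=\wh G(\F_q)$. For the other groups, removing the hat means taking $\F_q$-points, as in $B,T,U,P,M,U_P$. Here $q$ is a large power of $p$. The constants in $O(\cdot)$ and $\ll$ may depend on $F$ and on the ambient algebraic groups, but not on $q$. The symbol $\Av$ denotes an average over a finite set.

We view a parameter as a continuous cocycle, as a section of $\wh G\rtimes\Gamma\to\Gamma$, or as a homomorphism to $\LL G$, whichever is convenient. The inertia and wild inertia groups of $F$ are $I_F$ and $\Gamma_F^w$.

\subsection{The stacks}
Let $\wh H$ be a parabolic or Levi subgroup as above. Let $\fX_{\LL H}$ be the stack over $\F_p$ of \'etale $(\varphi,\Gamma)$-modules with $\LL H$-structure whose induced $\Gal(K/F)$-torsor is identified with the tautological one. It is a formal algebraic stack, locally of finite presentation (\cite[Theorem 1.2]{Mi24}; see \cite{L23B} for tame groups). Its reduced substack, taken over $\bFp$, is $\cX_{\LL H}$. By Fontaine's equivalence and Lang's theorem,
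\begin{equation}\label{eq:points}
\fX_{\LL H}(R)=[Z^1(\Gamma,\wh H(R))/\wh H(R)]
\end{equation}
for every finite local $\F_p$-algebra $R$.

We use two results of \cite{EG23}. First, $\cX_{\GL_n}$ is of finite type with affine stabilizers (Theorem 1.2.1 and \S3.4). Second, over an algebra of finite type, the Herr complex of an \'etale $(\varphi,\Gamma)$-module is perfect of amplitude $[0,2]$ and commutes with finite type base change (Theorem 5.1.22). The next lemma is included so that wild groups are covered. Like \cite{Mi24}, it proceeds by comparison with $\GL_n$.

\begin{lem}\label{lem:ft}
(1) For a closed embedding $\LL G\subset\GL_n$, the morphism $\fX_{\LL G}\to\fX_{\GL_n}$ is affine and of finite type.

(2) The morphism $\fX_{\LL P}\to\fX_{\LL M}$ is representable by algebraic stacks of finite type.

In particular $\cX_{\LL G}$ and $\cX_{\LL P}$ are of finite type, with affine stabilizers.
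\end{lem}

\begin{proof}
It suffices to test on algebras of finite type.

(1) Since $\LL G$ is reductive, $(\GL_n\times\Gal(K/F))/\LL G$ is affine. Write it as the zero scheme of an equivariant polynomial map $V\to V'$ between representations. A $(\varphi,\Gamma)$-module $D$ of rank $n$, together with the tautological torsor, gives $(\varphi,\Gamma)$-modules $V(D)$ and $V'(D)$. A lift of $D$ to $\fX_{\LL G}$ is an element of $H^0(V(D))$ mapping to zero in $H^0(V'(D))$. By the properties of the Herr complex, each of these two functors is the kernel of a map of vector bundles, hence an affine scheme of finite type.

(2) Filter $\wh U_P$ by normal subgroups of $\LL P$ whose successive quotients are representations of $\LL M$. Consider the problem of lifting an object across one such quotient $V$. The torsor, and the two operators on it, lift separately because the base is affine. Their failure to commute is a $2$-cochain $o$ in the Herr complex $C^\bullet$ of $V$. Continuity is preserved by extensions, so the groupoid of lifts is $[\{x\in C^1:\partial x=o\}/C^0]$. Replacing $C^\bullet$ by a complex of vector bundles in degrees $0,1,2$ exhibits this as an algebraic stack of finite type.
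\end{proof}

Let $\mathcal S$ be a constructible subset of a stack of finite type with affine stabilizers. Let $\#\mathcal S(\F_q)$ be its number of $\F_q$-points, each weighted by the inverse of its number of automorphisms. Suppose $\mathcal S$ has dimension $e$ and has $m$ irreducible components of that dimension. Then
\begin{equation}\label{eq:LW}
\#\mathcal S(\F_q)=(m+o(1))\,q^e
\end{equation}
as $q$ runs over the powers of a suitable $q_0$. This follows from the Lang--Weil estimate, after stratifying by quotient stacks \cite[Proposition 3.5.9]{Kr99}.

The map $\cX_{\LL P}\to\cX_{\LL G}$ is representable. The $\bFp$-points of its fibre over $\rho$ are the fixed points of $\rho(\Gamma)$ on $\wh G/\wh P$.

\subsection{Maximally nonsplit parameters}
For $S\subset\Delta$, let $\wh H_S\subset\wh U$ be generated by the root subgroups of the positive roots outside $S$, and put
$$\wh A_S=\wh U/\wh H_S\cong\mathbb G_a^S .$$
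If $S$ is $\Gamma$-stable, then $\wh B\rtimes\Gamma$ acts on $\wh A_S$ by \emph{affine} maps: $\wh U$ acts by translations and $\wh T\rtimes\Gamma$ by conjugation. A parameter into $\LL B$ is maximally nonsplit exactly when it has no fixed point on any $\wh A_a$, $a\in\Delta_F$. This is a constructible condition on $\cX_{\LL B}$, being the nonvanishing of classes in $H^1$ of perfect complexes.

\begin{lem}\label{lem:unique}
A maximally nonsplit parameter fixes only one point of $\wh G/\wh B$.
\end{lem}

\begin{proof}
Suppose $\rho$ fixes a point in the Bruhat cell of $w\neq1$. Then $w$ is fixed by $\Gamma$, and after conjugating by $\wh U$ we may assume that $\rho$ fixes $w\wh B$. So $\rho$ takes values in $(\wh B\cap w\wh Bw^{-1})\rtimes\Gamma$. Some orbit $a\in\Delta_F$ is made negative by $w^{-1}$. Then $\wh B\cap w\wh Bw^{-1}\subset\wh T\wh H_a$, and $\rho$ fixes the origin of $\wh A_a$.
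\end{proof}

\section{Elliptic parameters}

In this section algebraic groups are identified with their $\bFp$-points. A parameter into $\LL M$ is \emph{elliptic} if it normalizes no proper parabolic of $\wh M$. By choosing a minimal stable parabolic, every parameter into $\LL G$ can be conjugated into some $\LL P$ so that its Levi part is elliptic. Put $Z_M=(Z(\wh M)^\Gamma)^\circ$.

\begin{lem}\label{lem:torus}
Let $\Gamma$ act on a torus $S$ through a finite quotient $\Gal(E/F)$.

(1) The map $\ur:(S^\Gamma)^\circ\to H^1(\Gamma,S)$, which sends $z$ to the unramified homomorphism with Frobenius $z$, has finite kernel and cokernel.

(2) For finite $\Gamma$-stable subgroups $D\subset S$ we have $|Z^1(\Gamma,D)|\ll|D|$.
\end{lem}

\begin{proof}
(1) The restriction map to $\Hom(\Gamma_E,S)^{\Gal(E/F)}$ has finite kernel. The unramified homomorphisms form a copy of $S^\Gamma$ of finite index in the target. The composite with $\ur$ is $z\mapsto z^f$, where $f$ is the residue degree of $E/F$.

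(2) As $|D|$ is prime to $p$, the Euler characteristic formula gives $|Z^1(\Gamma,D)|=|D|\,|H^2(\Gamma,D)|$. By duality the last factor is at most $|\Hom(D,\mu(E))|\le|\mu(E)|^{\dim S}$.
\end{proof}

Call a finite group \emph{$p$-by-cyclic} if it has a normal $p$-subgroup with cyclic quotient.

\begin{lem}\label{lem:pcyc}
Let a finite group $Q$ act on a connected linear algebraic group $C$ which is not a torus.

(1) If $Q$ is a $p$-group and $C$ is reductive, then $(C^Q)^\circ$ is not a torus.

(2) If $Q$ is $p$-by-cyclic, then it normalizes a nontrivial unipotent subgroup of $C$.
\end{lem}

\begin{proof}
(1) Choose a finite field over which $C$ is split and the action is defined. The number of rational Borel subgroups is $1$ mod $p$, so $Q$ normalizes one. It acts linearly on the product of the root subgroups of maximal height, and so fixes a line there.

(2) We may assume that $C$ is reductive. By (1) we may then assume that $Q$ is cyclic, at the cost of losing reductivity. A single automorphism of a connected linear algebraic group normalizes a Borel subgroup \cite[Theorem 7.2]{St68}; take its unipotent radical.
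\end{proof}

For tame groups, the factorization through the normalizer of a torus in the next lemma is proved in \cite{L23}.

\begin{lem}\label{lem:ell}
Let $\rho:\Gamma\to\LL M$ be elliptic.

(1) $\rho(\Gamma)$ normalizes no nontrivial closed unipotent subgroup of $\wh M$. In particular $\rho(\Gamma_K^w)=1$.

(2) $\rho(\Gamma)$ normalizes a maximal torus of $\wh M$, and its connected centralizer is $Z_M$.

(3) Up to conjugacy and unramified twist by $Z_M$, there are only finitely many such $\rho$.
\end{lem}

\begin{proof}
(1) By \cite{BT71}, a nontrivial closed unipotent subgroup determines a proper parabolic which is stable under all automorphisms preserving that subgroup.

(2) The group $\Gamma$ acts on $C=(\wh M^{\rho(I_F)})^\circ$ through a cyclic quotient. So $C$ is a torus, by (1) and Lemma \ref{lem:pcyc}(2). Let $D$ be the derived group of the centralizer of $C$. Then $D^{\rho(I_F)}$ is finite. The group $(D^{\rho(\Gamma_F^w)})^\circ$ is reductive by (1), and a generator of tame inertia has finitely many fixed points on it. Hence it is a torus \cite[Corollary 10.12]{St68}. By Lemma \ref{lem:pcyc}(1), $D$ is trivial. Thus the centralizer of $C$ is a $\rho$-stable maximal torus.

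The connected centralizer of $\rho$ is a subtorus of $C$. Each of its cocharacters defines a $\rho$-stable parabolic, and so is central.

(3) We may assume that $\rho$ normalizes $\wh T$. There are finitely many possibilities for the induced map $\Gamma\to N_{\LL M}(\wh T)/\wh T$. The parameters inducing the same map as $\rho$ are classified up to $\wh T$-conjugacy by $H^1(\Gamma,\wh T)$, for the action through $\rho$. Now use (2) and Lemma \ref{lem:torus}(1).
\end{proof}

Unramified twisting is algebraic on $(\varphi,\Gamma)$-modules. So by (3) the elliptic locus of $\cX_{\LL M}$ is constructible.

\begin{lem}\label{lem:ellcount}
Suppose $\wh G$ is simple. Let $\wt L\subset M\rtimes\Gamma$ be a closed subgroup and put $L=\wt L\cap M$. The number of elliptic parameters which are sections of $\wt L\to\Gamma$ is $O(|L|)$, uniformly in $\wt L$.
\end{lem}

\begin{proof}
We first show the following. If $Q$ is a finite solvable group of order prime to $p$, and $\Lambda\subset\GL_n(\bFp)$ is finite, then the number of conjugacy classes of homomorphisms $f:Q\to\Lambda$ is bounded in terms of $Q$ and $n$.

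Choose $Q'\lhd Q$ of prime index $\ell$, and $x\in Q\setminus Q'$ of $\ell$-power order $m$. By induction we may fix $f|_{Q'}$. Then $f(x)$ lies in a single coset of the centralizer of $f(Q')$. Working in the group generated by this coset, we are reduced to bounding the number of classes of solutions of $y^m=1$ in a finite subgroup of $\GL_n(\bFp)$. By Sylow's theorem we may assume that this subgroup is an $\ell$-group. It is then monomial, so it has a normal abelian subgroup $D$ of index at most $n!$ with at most $n$ generators. The solutions in one coset of $D$ form at most $|H^1(\Z/m,D)|\le m^n$ classes. This proves the claim.

By Lemma \ref{lem:torus}(2), applied to $L\cap Z(\wh M)$, we may replace $\wh M$ by its adjoint group. The elliptic parameters now form finitely many $\wh M$-classes, so they factor through a fixed finite quotient $Q_0$ of $\Gamma/\Gamma_K^w$. We show that those in $\wt L$ form $O(1)$ classes under $L$.

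There is a normal subgroup $Q\subset Q_0$ of order prime to $p$ such that $Q_0/Q$ is $p$-by-cyclic. Indeed, take $K$ minimal, so that $\Gal(K/F)\subset S_3$. If $K/F$ is tame, let $Q$ be the image of inertia. Otherwise $\Gal(K/F)$ has a nontrivial normal $p$-subgroup, and so is $p$-by-cyclic. In that case let $Q$ be the image of the kernel of the unramified quotient $\Gamma_K\to\Z_p$.

By the claim, the restrictions $\rho|_Q$ form $O(1)$ classes under $L$. Fix one restriction, and let $C\subset\wh M$ be its centralizer. By Lemmas \ref{lem:pcyc}(2) and \ref{lem:ell}(1), $C^\circ$ is a torus. Also $C/C^\circ$ is bounded, since only finitely many $C$ occur up to conjugacy. So $L\cap C$ has a stable normal abelian subgroup of bounded rank and bounded index. Hence the set $H^1(Q_0/Q,L\cap C)$, which classifies the extensions of $\rho|_Q$, has bounded size.
\end{proof}

\section{Counting cocycles by characters}

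Identify $\mu=\mu_{p^\infty}(\bar F)$ with $\mu_{p^\infty}(\mathbb C)$. Then $\Gamma$ acts on the field $\Q(\mu)$, where characters of $p$-groups take their values. If a group with a homomorphism to $\Gamma$ acts on a $p$-group $H$, we always let it act on $\Irr(H)$ by
$$(g\chi)(h)=g\bigl(\chi(g^{-1}h)\bigr).$$

In this section $U$ is an arbitrary finite $p$-group. For trivial action and $\mu_p\subset F$, character formulas of the following kind go back to Yamagishi \cite{Ya95}; see also \cite{GB25}.

\begin{prop}\label{prop:formula}
Let $\Gamma$ act continuously on $U$. There are complex numbers $\epsilon(\chi)$ of absolute value $1$ such that
$$\frac{|Z^1(\Gamma,U)|}{|U|^{d+1}}=\sum_{\chi\in\Irr(U)^\Gamma}\frac{\epsilon(\chi)}{\chi(1)^d},$$
with the following properties.
\begin{itemize}
\item[(a)] $\epsilon(\chi)=1$ if $\chi$ is linear.
\item[(b)] For each $\Gamma$-stable subgroup $H\supset[U,U]$ there is a formula of the same shape, in which $\epsilon(\phi)=\epsilon(\Ind_H^U\phi)$ whenever $\Ind_H^U\phi$ is irreducible.
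\end{itemize}
\end{prop}

\begin{proof}
We prove a more general statement. Consider an extension of topological groups
$$1\to\wt U\to\cE\to\Gamma\to1,$$
where $\wt U$ is a discrete central extension of $U$ by $\mu$, and $\cE$ acts on $\mu$ through $\Gamma$ in the natural way. A tilde denotes preimages in $\wt U$. A continuous section $c$ of $\cE/\mu\to\Gamma$ gives a class in $H^2(\Gamma,\mu)=\Q_p/\Z_p$. Let $e(c)$ be its image under $\exp(2\pi i\,\cdot)$, and put
$$z(\cE)=|U|^{-d-1}\sum_ce(c).$$
Let $\Irr(\cE)$ be the set of $\cE$-fixed irreducible characters of $\wt U$ in which $\mu$ acts by the tautological scalars. We shall prove
$$z(\cE)=\sum_{\chi\in\Irr(\cE)}\epsilon(\chi)\chi(1)^{-d},\qquad|\epsilon(\chi)|=1,$$
with $\epsilon(\chi)=z(\cE/\ker\chi)$ for linear $\chi$. We shall also prove the analogue of (b) for open subgroups $\cE'\supset\mu[\wt U,\wt U]$ surjecting onto $\Gamma$. The proposition is the case $\cE=(\mu\times U)\rtimes\Gamma$.

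\emph{Step 1: a reduction formula.} Let $V\subset Z(U)$ be normal in $\cE/\mu$, with $\wt V$ abelian. Let $X$ be the set of retractions $\xi:\wt V\to\mu$. We claim that
\begin{equation}\label{eq:reduce}
z(\cE)=\sum_\xi[U:U_\xi]^{-d}\,z(\cE_\xi/\ker\xi),
\end{equation}
where subscripts denote stabilizers, and $\xi$ runs over representatives of the $\cE$-stable $U$-orbits in $X$.

Fix a section $\bar c$ of $\cE/\wt V$. It gives an action of $\Gamma$ on $\wt V$ and a class $o\in H^2(\Gamma,\wt V)$. We have
$$\sum_{c\text{ lifting }\bar c}e(c)=|V|^{d+1}\sum_{\xi\in X^\Gamma}\exp(2\pi i\,\xi_*o).$$
Indeed, the lifts form an empty set or a torsor under $Z^1(\Gamma,V)$, and $e(c)$ varies through the boundary map $H^1(\Gamma,V)\to H^2(\Gamma,\mu)$. Up to sign, this map is the cup product with the class of the $\Hom(V,\mu)$-torsor $X$. If $X^\Gamma$ is empty, it is nonzero by Tate duality, and both sides vanish. Otherwise $\wt V=\mu\times V$ as a $\Gamma$-module, and $o=(o_1,o_2)$. Then $X^\Gamma$ is dual to $H^2(\Gamma,V)$, so both sides vanish if $o_2\neq0$. If $o_2=0$, they agree because $|Z^1(\Gamma,V)|=|V|^{d+1}|H^2(\Gamma,V)|$. Summing over $\bar c$ and exchanging the two sums gives \eqref{eq:reduce}.

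\emph{Step 2: $U$ abelian.} Let $R\subset U$ be the radical of the commutator pairing. Elements $\chi\in\Irr(\cE)$ correspond to $\cE$-fixed retractions of $\wt R$, and have degree $[U:R]^{1/2}$. So \eqref{eq:reduce} with $V=R$ gives the desired formula, with
$$\epsilon(\chi)=\chi(1)^d\,z(\cE/\ker\chi).$$

To see that $|\epsilon(\chi)|=1$ we may assume $R=1$. Then $|z(\cE)|^2=z(\cE_2)$, where $\cE_2$ is the quotient of $\cE\times_\Gamma\cE$ by the diagonal $\mu$. Apply \eqref{eq:reduce} to $\cE_2$, with $V$ the diagonal of $U\times U$. There is a single orbit, of size $|U|$, and for the diagonal retraction the reduced extension is $\mu\rtimes\Gamma$. Hence $|z(\cE)|^2=|U|^{-d}$, as required.

For (b), define the constants for $\cE'$ in the same way, and suppose $\chi=\Ind\phi$ is irreducible. Then the stabilizer in $\cE$ of the central character of $\phi$ is exactly $\cE'$. Let $R'$ be the radical for $\cE'$. Apply \eqref{eq:reduce} to $\cE/\ker\chi$ with $V=R'/R$. There is again a single orbit, and we get $z(\cE/\ker\chi)=[\cE:\cE']^{-d}z(\cE'/\ker\phi)$. This says $\epsilon(\chi)=\epsilon(\phi)$.

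\emph{Step 3: $U$ nonabelian.} We induct on $|U|$. Take $V=[U,U]\cap Z(U)\neq1$. The commutator map $U\to\Hom(V,\mu)$ kills $[U,U]$, so $\wt V$ is abelian. By Clifford theory, induction gives a bijection
$$\coprod_\xi\Irr(\cE_\xi/\ker\xi)\to\Irr(\cE)$$
which multiplies degrees by $[U:U_\xi]$. We transport the constants along it, and \eqref{eq:reduce} gives the formula. The assertion about linear characters is preserved.

For (b), define the constants for all $\xi$ in a stable orbit by conjugation, and apply \eqref{eq:reduce} to $\cE'$ with the same $V$. The induction hypothesis applies to each resulting subgroup $\cE'_\xi/\ker\xi\subset\cE_\xi/\ker\xi$. Transitivity of induction finishes the proof.
\end{proof}

\section{The character degree problem I: square roots}\label{sec:roots}

Let $\wh G$ be any pinned connected reductive group over $\F_p$, and let $\delta$ be a pinned automorphism of finite order. Fix a faithful representation of $\wh G\rtimes\langle\delta\rangle$. We use the following finiteness statement.
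\begin{itemize}
\item[(F)] The elements of $G_q\delta$ with a given characteristic polynomial form $O(1)$ classes under $G_q$.
\end{itemize}
Indeed, over $\bFp$ the semisimple elements of a given order form finitely many classes. Their centralizers are reductive, and a reductive group, connected or not, has finitely many unipotent classes (\cite{Lu76}, \cite[I.4.1]{Sp82}). So each fibre of the characteristic polynomial consists of finitely many geometric classes. The classes of a given dimension in a fibre are the irreducible components of a fibre of one fixed morphism of finite type, so their number is bounded. The component groups of centralizers are bounded for the same reason. Lang's theorem now gives (F).

For $c\in G_q\delta$, let $\iota(c)$ be the number of unipotent $u\in G_q$ with $c^{-1}uc=u^{-1}$. For a subset $X\subset G_q\delta$, put
$$\Phi(X)=\Av_{c\in X}\iota(c)^{1/2}.$$
If $s\in G_q\delta$ normalizes a $p$-subgroup $H\subset G_q$, put
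$$\zeta_H(s)=\sum_{\chi\in\Irr(H),\ \chi^s=\bar\chi}\chi(1)^{-1}.$$

The next lemma combines the twisted Frobenius--Schur indicator \cite{KM90} with an observation in the spirit of Brauer and Fowler \cite{BF55}: two square roots of the same element invert their quotient.

\begin{lem}\label{lem:sqrt}
$\zeta_H(s)\ll\Phi(sH)^2$.
\end{lem}

\begin{proof}
All elements of $sH$ have the same characteristic polynomial. So by (F), $sH$ meets $n=O(1)$ classes $\Omega$. Put $\eta_\Omega=|\Omega\cap sH|/|H|$. For a unitary irreducible representation $\pi$ of $H$ with character $\chi$, put
$$T_\Omega(\pi)=\frac1{|H|}\sum_{c\in\Omega\cap sH}\pi(s^{-2}c^2).$$
We use the Hilbert--Schmidt norm. Clearly
\begin{equation}\label{eq:sup}
\|T_\Omega(\pi)\|^2\le\eta_\Omega^2\,\chi(1).
\end{equation}
If $c,c'\in sH$ have the same square, then $c$ inverts the unipotent element $c^{-1}c'$. So Plancherel's formula gives
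\begin{equation}\label{eq:planch}
\sum_\pi\chi(1)\|T_\Omega(\pi)\|^2=\frac{\#\{c,c'\in\Omega\cap sH:c^2=c'^2\}}{|H|}\le\eta_\Omega\,\iota(\Omega).
\end{equation}

Suppose $\chi^s=\bar\chi$, say $\pi(s^{-1}hs)=W\overline{\pi(h)}W^{-1}$ with $W$ unitary. By Schur orthogonality,
$$\sum_\Omega T_\Omega(\pi)=\Av_{h\in H}\pi(s^{-1}hs)\pi(h)=\frac{W\cdot{}^tW^{-1}}{\chi(1)},$$
which has squared norm $\chi(1)^{-1}$. So we can assign to $\chi$ a class $\Omega$ with $\|T_\Omega(\pi)\|^2\ge n^{-2}\chi(1)^{-1}$. By \eqref{eq:planch}, at most $n^2\eta_\Omega\iota(\Omega)$ characters are assigned to $\Omega$. By \eqref{eq:sup}, each of them has $\chi(1)^{-1}\le n\eta_\Omega$. Therefore
$$\zeta_H(s)\le n^3\sum_\Omega\eta_\Omega^2\,\iota(\Omega)\le n^3\,\Phi(sH)^2.\qedhere$$
\end{proof}

\begin{lem}\label{lem:mean}
For a $\delta$-stable standard parabolic, $\Av_{s\in M\delta}\Phi(sU_P)^2\ll1$.
\end{lem}

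\begin{proof}
For a class $\Omega\subset G_q\delta$, put $\eta_\Omega(s)=|\Omega\cap sU_P|/|U_P|$ and $z_\Omega=|G_q|/|\Omega|$. We first prove
\begin{equation}\label{eq:lusztig}
\sum_\Omega z_\Omega\,\eta_\Omega(s)^2\ll|C_M(s)|,
\end{equation}
which is a counting form of Lusztig's inequality \cite[Proposition 1.2]{Lu84}.

By Harish-Chandra theory \cite[Chapter 9]{Ca85}, parabolic induction and restriction between $M$ and $G_q$ send irreducible representations to representations of bounded length. By Clifford theory the same holds for $M\langle\delta\rangle$ and $G_q\langle\delta\rangle$. So the matrix of parabolic induction has bounded row and column sums, and hence bounded operator norm on class functions. Apply it to $|C_M(s)|$ times the characteristic function of the class of $s$. This function has mean square $|C_M(s)|$ on $M\delta$. Its induction takes the value $z_\Omega\eta_\Omega(s)$ on $\Omega$. This gives \eqref{eq:lusztig}.

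By (F) for $\wh G$, each $s$ has $\eta_\Omega(s)\ne0$ for only $O(1)$ classes $\Omega$. By (F) for $\wh M$, each $\Omega$ has $\eta_\Omega(s)\neq0$ for only $O(1)$ classes $[s]$ under $M$. Hence
$$\Av_s\Phi(sU_P)^2\ll\sum_{[s]}\sum_\Omega\frac{\eta_\Omega(s)^2\iota(\Omega)}{|C_M(s)|}\ll\sum_\Omega\frac{\iota(\Omega)}{z_\Omega}=\frac1{|G_q|}\sum_{c\in G_q\delta}\iota(c).$$
A given $u$ is inverted by at most $|C_{G_q}(u)|$ elements $c$. So the right side is at most the number of unipotent classes of $G_q$, which is bounded.
\end{proof}

Call the $M$-orbit $[\theta]$ of $\theta\in\Irr(U_P)$ \emph{$\delta$-real} if $\theta^s=\bar\theta$ for some $s\in M\delta$. These $s$ form a coset of the stabilizer of $\theta$. So the two lemmas give
\begin{equation}\label{eq:real}
\sum_{[\theta]\ \delta\text{-real}}\theta(1)^{-1}=\Av_{s\in M\delta}\zeta_{U_P}(s)\ll1 .
\end{equation}

\begin{prop}\label{prop:zeta}
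Let $\Gamma$ act on $\wh G$ by pinned automorphisms through a finite quotient, and let $\wh P$ be $\Gamma$-stable. Then
$$\sum_{[\theta]}\theta(1)^{-d}\ll1,$$
where $[\theta]$ runs over the $\Gamma$-stable $M$-orbits in $\Irr(U_P)$.
\end{prop}

\begin{proof}
If $d=1$, choose $\gamma\in\Gamma$ with $p$-adic cyclotomic character $-1$, and let $\delta$ be its action on $\wh G$. Every $\Gamma$-stable orbit is $\delta$-real, so \eqref{eq:real} applies.

If $d\ge2$, apply \eqref{eq:real} to $\wh G\times\wh G$, with $\delta$ exchanging the factors. The map $[\theta]\mapsto[\theta\boxtimes\bar\theta]$ is injective, has $\delta$-real values, and squares degrees.
\end{proof}

\section{The character degree problem II: the extremal characters}

In this section $\wh G$ is adjoint of rank $r\geq1$. Let $S\subset\Delta$ be nonempty. For $\psi\in\Irr(H_S)$, let $A_\psi\subset A_S$ be its stabilizer, and put
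$$w(\psi)=\frac{|A_\psi|^{1/2}}{q^{|S|}\,\psi(1)}\le1 .$$
Brackets now denote $B$-orbits. Unless stated otherwise, actions on $A_S$ are the affine ones.

\subsection{Step 1: one automorphism}
Let $\delta$ be as in Section \ref{sec:roots}, with $\delta S=S$. Put
$$Y_\psi=\{s\in B\delta/H_S:\psi^s=\bar\psi\}.$$

\begin{lem}\label{lem:special}
We have $\sum_{[\psi]}w(\psi)\ll q^{-1/2}$, where the sum is over the orbits for which some element of $Y_\psi$ acts nontrivially on $A_S$.
\end{lem}

\begin{proof}
Write $s\in B\delta/H_S$ as $ut$, with $u\in A_S$ and $t\in T\delta$. For each $\delta$-orbit $o\subset S$, the space $A_o/(1-t)A_o$ has dimension at most $1$. Let $\mathcal J(s)$ be the set of $o$ for which this space is a line in which the image of $u$ is zero, and put $j(s)=|\mathcal J(s)|$.

Since $\wh G$ is adjoint, $T^\delta$ scales the spaces $A_o$ independently. So the conjugacy orbits of $T^\delta A_S$ on $A_St$ are classified by $\mathcal J(s)$. The orbit of $s$ has density comparable to $q^{-j(s)}$. As $\iota$ is a nonnegative class function, it follows that $\Phi(sH_S)\ll q^{j(s)}\Phi(tU)$. Lemmas \ref{lem:sqrt} and \ref{lem:mean} now give
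\begin{equation}\label{eq:weighted}
\sum_{[\psi],\,Y_\psi\ne\emptyset}\psi(1)^{-1}\Av_{s\in Y_\psi}q^{-j(s)}=\Av_{s\in B\delta/H_S}q^{-j(s)}\zeta_{H_S}(s)\ll\Av_{t\in T\delta}\Phi(tU)^2\ll1 .
\end{equation}

Let $\psi$ be as in the statement. Since $Y_\psi$ is a coset, at least half of its elements act nontrivially on $A_S$. These have $j(s)\le|S|-1$. So there is a set $\mathcal J$, of size $j\le|S|-1$, such that $\mathcal J(s)=\mathcal J$ for a proportion at least $2^{-r-1}$ of $Y_\psi$. At least the same proportion is attained on some coset of $A_\psi$ in $Y_\psi$. For fixed $t$, the elements $ut$ with $\mathcal J(ut)=\mathcal J$ lie in a subspace of codimension $j$. Hence $|A_\psi|\ll q^{|S|-j}$, and
$$w(\psi)\ll\frac{q^{-(|S|+j)/2}}{\psi(1)}\le\frac{q^{-1/2}q^{-j}}{\psi(1)}\ll\frac{q^{-1/2}}{\psi(1)}\Av_{s\in Y_\psi}q^{-j(s)} .$$
Now sum, using \eqref{eq:weighted}.
\end{proof}

\subsection{Step 2: the whole Galois group}
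For the rest of this section $\wh G$ is also simple, $\Gamma$ acts on it by pinned automorphisms, and $S$ is $\Gamma$-stable.

\begin{dfn}
A character $\psi\in\Irr(H_S)$ with $\Gamma$-stable $B$-orbit is \emph{free} if its stabilizer in $B\rtimes\Gamma$ acts trivially on $A_S$.
\end{dfn}

\begin{prop}\label{prop:free}
We have $\sum_{[\psi]}w(\psi)^d\ll q^{-1/2}$, where the sum is over the $\Gamma$-stable orbits which are not free.
\end{prop}

\begin{proof}
If $d\ge2$, apply Lemma \ref{lem:special} to $\wh G\times\wh G$ with $\delta$ exchanging the factors. Every $\psi\boxtimes\bar\psi$ satisfies its hypothesis, and $w(\psi\boxtimes\bar\psi)=w(\psi)^2$.

Let $d=1$, and choose $\delta$ as in the proof of Proposition \ref{prop:zeta}. Then $Y_\psi$ is nonempty. By Lemma \ref{lem:special} we may assume that $Y_\psi$ acts trivially on $A_S$. So does the stabilizer $B_\psi$, and in particular $A_\psi=0$.

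Since $\psi$ is not free, its stabilizer in $B\rtimes\Gamma$ acts nontrivially on $A_a$ for some orbit $a\subset S$. The character $\Ind_{H_S}^{H_a}\psi$ is irreducible and has the same value of $w$. Its orbit determines $[\psi]$, and its stabilizer is $H_a$ times that of $\psi$. So we may assume $S=a$. Put $k=|a|$.

Let $\wh P$ be the parabolic whose Levi has simple roots $a$. Each $\psi$ lies over a $\Gamma$-stable $M$-orbit of characters $\theta\in\Irr(U_P)$, and $w(\psi)\le q^{-k}\theta(1)^{-1}$. By Proposition \ref{prop:zeta}, it suffices to show that only $O(q^{k-1})$ of the remaining orbits $[\psi]$ lie over a given $M$-orbit.

Either $\wh M$ has type $A_1^k$ and $H_a\cap M=1$, or $\wh M$ has type $A_2$, $k=2$, and $H_a\cap M$ is the highest root subgroup. For $x=mB\in P/B$, with $m\in M$, put $Z_x=m(H_a\cap M)m^{-1}$. Fix $\theta$, with stabilizers $L\subset M$ and $\wt L\subset M\rtimes\Gamma$. By Clifford theory, the orbits $[\psi]$ over the orbit of $\theta$ correspond to the $L$-orbits of pairs $(x,\kappa)$, where $x\in P/B$ and $\kappa$ is an irreducible character of $(L\cap Z_x)U_P$ over $\theta$. The stabilizer of $\psi$ is conjugate to $U_PZ_x\wt L_{x,\kappa}$. For each $x$ there are at most $|L\cap Z_x|$ choices of $\kappa$.

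\emph{Pairs with $L\cap Z_x=1$.} Here $\kappa=\theta$. Let $\Lambda$ be the image of $\wt L$ in the automorphism group of $\wh M^{\rm ad}$. As $[\psi]$ is $\Gamma$-stable, $Lx$ is a $\Lambda$-orbit. As $\psi$ is not free, $\Lambda_x\neq1$. Each such orbit accounts for at least $|\Lambda|/2$ pairs $(g,x)$ with $1\neq g\in\Lambda$ and $gx=x$. So the number of these orbits is at most $2\max_{g\neq1}|(P/B)^g|$.

This maximum is $O(q^{k-1})$. For $(\mathbb P^1)^k$ this is clear. In type $A_2$, a nonscalar matrix fixes $O(q)$ flags. An outer automorphism fixes only flags $(\ell,\ell^\perp)$ with $\ell$ isotropic for some nondegenerate bilinear form in three variables. Such a form is not alternating, so $\ell$ lies on a conic.

\emph{Pairs with $L\cap Z_x\ne1$.} These occur only in type $A_2$. Let $L_0=L\cap Z(\wh M)$. Since $B_\psi$ acts trivially on $A_a$, we have $L_{x,\kappa}\subset(L\cap Z_x)L_0$. A transvection determines its flag, so the sets $((L\cap Z_x)\setminus\{1\})L_0$ are disjoint. The number of orbits is therefore
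$$\frac1{|L|}\sum_{(x,\kappa)}|L_{x,\kappa}|\le\frac q{|L|}\sum_{x:\,L\cap Z_x\neq1}|L\cap Z_x|\,|L_0|\le2q=2q^{k-1}.\qedhere$$
\end{proof}

\subsection{Step 3: characters living on regular elements}
Let $I\subset\Delta$ and $\phi\in\Irr(H_I)$. Let $S(\phi)$ be the set of $\alpha\in\Delta$ such that the linear characters $\lambda$ of $A_{\{\alpha\}}$ with $\lambda\phi=\phi$ form a subgroup of index at most $2r$. It contains $I$ and depends only on $[\phi]$. By orthogonality,
\begin{equation}\label{eq:mass}
\alpha\in S(\phi)\iff\frac1{|H_I|}\sum_{u\in H_{I\cup\{\alpha\}}}|\phi(u)|^2\ge\frac1{2r}.
\end{equation}

\begin{lem}\label{lem:regular}
(1) The characters $\chi\in\Irr(U)$ with $S(\chi)=\emptyset$ form $O(1)$ orbits under $T$.

(2) If $\chi\in\Irr(U)$ does not factor through $A_\Delta$, then $\chi(1)\ge q/3$.
\end{lem}

\begin{proof}
(1) The elements of $U$ outside all the $H_{\{\alpha\}}$ are regular unipotent, so their centralizers have order $O(q^r)$ \cite{St65}. By \eqref{eq:mass}, they carry at least half of the mass of $|\chi|^2$. Column orthogonality shows that there are $O(q^r)$ such $\chi$.

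This set of characters is stable under twisting by characters of $A_\Delta$. Let $\mathcal T$ be one twist class, and let $R\subset A_\Delta$ be generated by the image of the common support of its members. Then $\mathcal T$ is a torsor under the dual group of $R$, and $R$ contains a vector $x$ with no zero coordinate. If $t\in T$ preserves $\mathcal T$, then it preserves $R$ and has at most $|R^t|$ fixed points on $\mathcal T$.

Consider the pairs $(t,y)$, with $t$ preserving $\mathcal T$ and $y\in R^t$, for which $\{\alpha:\alpha(t)=1\}$ is a given subset of $\Delta$. They inject into $R$ by $(t,y)\mapsto tx+y$, because the coordinates outside that subset determine $t$. Hence $\sum_{\chi\in\mathcal T}|T_\chi|\le2^r|R|=2^r|\mathcal T|$. The number of orbits is thus $|T|^{-1}\sum_\chi|T_\chi|\ll1$.

(2) Let $\beta$ be a root of maximal height whose root subgroup is not in $\ker\chi$. It is not simple. Write $\beta=\alpha'+i\alpha$, with $\alpha$ simple, $i\ge1$, and $\alpha'$ a positive root such that $\alpha'-\alpha$ is not a root. By inspection of the systems of rank two, every root $n\alpha'+m\alpha$ with $n\ge2$ is higher than $\beta$.

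Modulo the subgroups of these roots, the subgroups of the roots $\alpha'+m\alpha$ form a vector group $V$, and the representation restricts to $V$. The root subgroup of $\alpha$ acts linearly on $V$, and by Chevalley's formula
$$x_\alpha(t)e_{\alpha'}=\sum_m\pm t^me_{\alpha'+m\alpha}.$$
View characters of $V$ as linear forms. Some constituent $\ell$ of $\chi|_V$ has $\ell(e_\beta)\ne0$. Then $t\mapsto\ell(x_\alpha(t)e_{\alpha'})$ is a nonconstant polynomial of degree at most $3$. So $\ell$ has at least $q/3$ conjugates, and all of them occur in $\chi|_V$.
\end{proof}

\section{Counting parameters}

We return to an arbitrary $L$-group. For $\tau\in Z^1(\Gamma,T)$, let $|U|^{d+1}m(\tau)$ be the number of maximally nonsplit $\rho\in Z^1(\Gamma,B)$ with toral part $\tau$. Let $|U|^{d+1}m'(\tau)$ be the number of $\rho$ with toral part $\tau$ which fix only finitely many $\bFp$-points of $\wh G/\wh B$. By Lemma \ref{lem:unique}, $m\le m'$.

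\begin{prop}\label{prop:count}
(1) For every $\wh P$,
$$\frac1{|M|}\sum_{\rho\in Z^1(\Gamma,M)\text{ elliptic}}\frac{|Z^1(\Gamma,{}_\rho U_P)|}{|U_P|^{d+1}}\ll1,$$
where ${}_\rho U_P$ is $U_P$ with the action through $\rho$.

(2) We have
$$\frac1{|T|}\sum_{\tau\in Z^1(\Gamma,T)}\Bigl(\bigl|m(\tau)-q^{|J(\tau)|}\bigr|+\bigl|m'(\tau)-q^{|J(\tau)|}\bigr|\Bigr)\ll q^{-1/2}.$$
\end{prop}

The proof occupies the rest of this section.

\subsection{Reduction to simple groups}
The summands depend only on the image of the cocycle modulo the centre of $\wh G$. By Lemma \ref{lem:torus}(2), applied to the $\F_q$-points of the centre, we may assume that $\wh G$ is adjoint.

It is then a product of groups induced from simple adjoint groups over finite extensions of $F$. The summand in (1) and the functions $m$, $m'$, $q^{|J(\tau)|}$ are multiplicative in products. For each factor, the last three have bounded normalized sum, by (1) for $\wh P=\wh B$ together with (2). So both estimates pass to products. Both are unchanged by Shapiro's equivalence, which preserves $|U_P|^d$ and the characters $\tau_a$.

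We therefore assume that $\wh G$ is simple and adjoint.

\subsection{The proof of (1)}
By Proposition \ref{prop:formula}, the sum is at most
$$\sum_{[\theta]}\theta(1)^{-d}\,\frac{\#\{\text{elliptic }\rho\text{ fixing }\theta\}}{|M_\theta|},$$
taken over the $\Gamma$-stable $M$-orbits in $\Irr(U_P)$. The fraction is bounded by Lemma \ref{lem:ellcount}. Now apply Proposition \ref{prop:zeta}.

\subsection{Removing the contracted families}
Let $|U|^{d+1}n(\tau)$ be the number of $\rho$ with toral part $\tau$ which act nontrivially on every $A_a$. If $\rho$ acts trivially on $A_a$, then $a$ is a single root and $\rho$ fixes a projective line in $\wh G/\wh B$ pointwise. Hence $m\le m'\le n$. Our first goal is
\begin{equation}\label{eq:n}
\frac1{|T|}\sum_\tau\bigl|n(\tau)-q^{|J(\tau)|}\bigr|\ll q^{-1/2}.
\end{equation}

Let $\Delta_\tau$ be the set of $\Gamma$-fixed simple roots $\alpha$ with $\alpha\circ\tau=1$. By inclusion and exclusion, and Proposition \ref{prop:formula} for the action through $\tau$,
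\begin{equation}\label{eq:sieve}
n(\tau)=\sum_{I\subset\Delta_\tau}(-1)^{|I|}\frac{|Z^1(\Gamma,{}_\tau H_I)|}{|U|^{d+1}}
=\sum_{I\subset\Delta_\tau}\frac{(-1)^{|I|}}{q^{(d+1)|I|}}\sum_{\phi\in\Irr(H_I)^\tau}\frac{\epsilon(\phi)}{\phi(1)^d},
\end{equation}
where the constants satisfy (a) and (b) of that proposition.

By Lemma \ref{lem:torus}(2), a given $\phi$ is fixed by $O(|T_\phi|)$ cocycles $\tau$. So there are $O(q^{|I|}|T|)$ pairs $(\tau,\phi)$ with $\phi$ in a given $B$-orbit. After summing absolute values over $\tau$ and dividing by $|T|$, the orbit $[\phi]$ therefore contributes
$$O\bigl((q^{|I|}\phi(1))^{-d}\bigr),$$
and it contributes only if it is $\Gamma$-stable. Call a set of $\Gamma$-stable orbits \emph{negligible} if these bounds add up to $O(q^{-1/2})$.

\emph{Terms with $S(\phi)=\emptyset$.} Here $I=\emptyset$. By Lemma \ref{lem:regular}, the characters which do not factor through $A_\Delta$ are negligible. The characters of $A_\Delta$ all have $S(\phi)=\emptyset$ and $\epsilon(\phi)=1$. By Shapiro's lemma, the number fixed by $\tau$ is
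$$|\Hom_\Gamma({}_\tau A_\Delta,\mu_p)|=q^{|J(\tau)|}.$$
This is the main term.

\emph{Terms with $S=S(\phi)\neq\emptyset$.} The set $S$ is $\Gamma$-stable. Let $\psi$ be a constituent of $\phi|_{H_S}$; its $B$-orbit is $\Gamma$-stable. Put $D=H_I/H_S$. The characters $\lambda$ of $D$ with $\lambda\phi=\phi$ have index $h\le(2r)^r$. So exactly $h$ irreducible characters of $H_I$ lie over $\psi$, namely the twists of $\phi$.

Write $\phi|_{H_S}=e(\psi_1+\dots+\psi_t)$ with the $\psi_i$ distinct. Then $e^2t=|D|/h$ and $t\ge|D|/|A_\psi|$. Hence
$$\frac1{q^{|I|}\phi(1)}=\frac1{q^{|I|}et\,\psi(1)}\le h^{1/2}w(\psi).$$
By Proposition \ref{prop:free}, the terms for which $\psi$ is not free are negligible.

Call $\chi\in\Irr(U)$ \emph{exceptional} if its orbit is $\Gamma$-stable, $S(\chi)\ne\emptyset$, and the constituents of $\chi|_{H_{S(\chi)}}$ are free. Suppose that the character $\psi$ above is free. Then $\chi=\Ind_{H_S}^U\psi=\Ind_{H_I}^U\phi$ is irreducible of degree $q^{|I|}\phi(1)$. Moreover $S(\chi)\supset S$, and $[\chi]$ determines $[\phi]$. By the case $I=\emptyset$ of the previous paragraph, the terms for which $\chi$ is not exceptional are negligible.

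\emph{The remaining terms cancel.} They are the terms for which $\Ind_{H_I}^U\phi$ is an exceptional character $\chi$, necessarily fixed by $\tau$. Fix such a $\chi$, put $S=S(\chi)$, and let $\psi$ be any constituent of $\chi|_{H_S}$.

For $g\in\Gamma$ there is $u\in U$ such that $u^{-1}\tau(g)$ stabilizes $\psi$, where $\tau$ is viewed as a section. This element acts trivially on $A_S$, while $\tau(g)$ fixes the origin. So $u\in H_S$. Thus $\tau$ fixes $\psi$, and $S\subset\Delta_\tau$.

If $\chi$ is induced from $H_I$, then $I\subset S$. Conversely, let $I\subset S$. Then $\chi|_{H_I}$ has $q^{|I|}$ constituents. Each has the form $\Ind_{H_S}^{H_I}\psi$, so is fixed by $\tau$, has degree $q^{-|I|}\chi(1)$, and induces $\chi$. By Proposition \ref{prop:formula}(b), the total contribution of $\chi$ to \eqref{eq:sieve} is
$$\sum_{I\subset S}(-1)^{|I|}\,\epsilon(\chi)\chi(1)^{-d}=0 .$$
This proves \eqref{eq:n}.

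\subsection{Split extension classes}
It remains to show that $|T|^{-1}\sum_\tau(n(\tau)-m(\tau))\ll q^{-1/2}$. Fix $a\in\Delta_F$ and put $k=|a|$. We must count the $\rho$ which act nontrivially on $A_a$ but have a fixed point there. This is a condition on the image $\bar\rho\in Z^1(\Gamma,B/H_a)$.

For $\psi\in\Irr(H_a)$, let $L=B_\psi/H_a$, and let $\nu(\psi)$ be the number of such $\bar\rho$ which fix $\psi$. Apply Proposition \ref{prop:formula} to $H_a$, twisted by a lift of $\bar\rho$. The count, divided by $|T||U|^{d+1}$, is at most
\begin{equation}\label{eq:split}
\sum_{[\psi]\ \Gamma\text{-stable}}\frac{\nu(\psi)}{|L|}\,\bigl(q^k\psi(1)\bigr)^{-d}.
\end{equation}
If $\psi$ is free then $\nu(\psi)=0$.

By Lemma \ref{lem:torus}(2), there are $O(|L/A_\psi|)$ possible toral parts $\tau$. Fix one, and let $A$ be $A_a$ with the linear action through $\tau$. Any two of our $\bar\rho$ with this toral part differ by a coboundary of $A$ with values in $A_\psi$. There are $|A_\psi|\,|(A/A_\psi)^\Gamma|/|A^\Gamma|$ such coboundaries. Therefore
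$$\frac{\nu(\psi)}{|L|}\ll\max_\tau\frac{|(A/A_\psi)^\Gamma|}{|A^\Gamma|}.$$

Suppose $k\le2$. The image of $\Gamma$ in $\GL(A)$ is an extension of a cyclic group by a diagonal group, whose order is prime to $p$. So invariants and coinvariants have the same order on every quotient of $A$, and the last ratio is at most $1$. Proposition \ref{prop:free} then bounds \eqref{eq:split} by $O(q^{-1/2})$.

Suppose $k=3$, and choose $g\in\Gamma$ permuting $a$ cyclically. Then $|(A/A_\psi)^\Gamma|\le|A/(g-1)A|\le q$. Here $H_a=U_P$, for a parabolic with $P/B=\mathbb P^1(\F_q)^3$. The $\Gamma$-stable $B$-orbits inside the $M$-orbit of $\psi$ correspond to stable orbits of $M_\psi$ on $P/B$. By Burnside's lemma, their number is at most an average of $|(P/B)^s|$ over elements $s\in Mg$, hence at most $q+1$. By Proposition \ref{prop:zeta}, \eqref{eq:split} is $O(q^{2-3d})$.

This completes the proof of Proposition \ref{prop:count}.\qed

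\section{Top-dimensional components}

\begin{thm}\label{thm:top}
We have $\dim\cX_{\LL G}=dN$. The components of dimension $dN$ are in bijection with the labels, in the way described in Theorem \ref{thm:B}.
\end{thm}

\begin{proof}
Let $\cX_{\LL P}^{\rm ell}\subset\cX_{\LL P}$ be the locus where the Levi part is elliptic. By \eqref{eq:points}, \eqref{eq:LW} and Proposition \ref{prop:count}(1),
\begin{equation}\label{eq:dimell}
\dim\cX_{\LL P}^{\rm ell}\le d\dim\wh U_P .
\end{equation}
The images of these loci cover $\cX_{\LL G}$. For $\wh P\neq\wh B$ they have dimension less than $dN$, and $\dim\cX_{\LL B}\le dN$.

We divide $\cX_{\LL B}$ into three constructible parts. The first consists of the parameters fixing infinitely many points of $\wh G/\wh B$. On it the map to $\cX_{\LL G}$ has fibres of positive dimension, so its image has dimension less than $dN$. The second consists of the other parameters that are not maximally nonsplit. It has $O(q^{dN-1/2})$ points by Proposition \ref{prop:count}(2), so it too has dimension less than $dN$. The third is the maximally nonsplit locus, which we now decompose.

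By Lemma \ref{lem:torus}(1) there are finitely many labels $(J,C)$. Each $C$ is an irreducible constructible subset of $\cX_{\LL T}$, of dimension
$$\dim Z_J-\dim\wh T^\Gamma=-|J| .$$
The subset $C^\circ=\{\tau\in C:J(\tau)=J\}$ is dense in $C$, because the roots in orbits outside $J$ are nontrivial on $Z_J$. The sets $C^\circ$ partition $\cX_{\LL T}$.

Let $\Sigma_{J,C}$ be the maximally nonsplit locus over $C^\circ$. By Proposition \ref{prop:count}(2),
$$\#\Sigma_{J,C}(\F_q)=q^{dN}\bigl(q^{|J|}\,\#C^\circ(\F_q)+o(1)\bigr)=(1+o(1))\,q^{dN}.$$
So $\Sigma_{J,C}$ has dimension $dN$, and has exactly one component of that dimension. By Lemma \ref{lem:unique}, the fibre of $\cX_{\LL B}\to\cX_{\LL G}$ through a maximally nonsplit parameter is a single point. Hence the images of the $\Sigma_{J,C}$ are disjoint, and each has exactly one component of dimension $dN$.
\end{proof}

\section{The topological Breuil--M\'ezard conjecture}

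We still have to exclude components of smaller dimension. Following \cite{EG23}, we do so by lifting to characteristic zero. The cyclotomic character has Hodge--Tate weight $1$, and $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$.

We use a standard dimension formula. Let $\mathcal Y$ be an algebraic stack of finite type over $\cO/\varpi$. Suppose its deformation groupoid at a rational point $y$ is the quotient of $\operatorname{Spf}R$ by the formal group of a smooth group $\wh H$. Comparing with a smooth chart gives
\begin{equation}\label{eq:versal}
\dim_y\mathcal Y=\dim R-\dim\wh H .
\end{equation}

\begin{prop}\label{prop:lift}
Every parameter $\bar\rho:\Gamma\to\LL G(\bFp)$ has a de Rham lift of regular Hodge type.
\end{prop}

\begin{proof}
We may assume that $\bar\rho$ has values in $\LL P$ and has elliptic Levi part $\bar\rho_M$. By Lemma \ref{lem:ell}(2), we may also assume that $\bar\rho_M$ normalizes $\wh T$.

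\emph{Step 1: the Levi part} (compare \cite{L23} for tame groups). Consider the group generated by the torsion of $\wh T(\bar\Z_p)$ and the finite group $N_{\wh M}(\wh T)(\Z)\rtimes\Gal(K/F)$. It surjects onto $N_{\LL M}(\wh T)(\bFp)$, with kernel $X_*(\wh T)\otimes\Q_p/\Z_p$. The $H^2$ of this kernel is dual to $H^0(\Gamma,X^*(\wh T)\otimes\Z_p(1))=0$. So $\bar\rho_M$ has a lift $\rho_0$ which normalizes $\wh T$ and factors through some finite $\Gal(E/F)$.

Choose a strictly dominant cocharacter $\lambda$ of $\wh T$ for $\wh G$, divisible by $\#k_E^\times$. Choose one embedding $\sigma:E\to\bar\Q_p$ above each embedding of $F$, and let $\chi_\sigma$ be the corresponding Lubin--Tate character of $\Gamma_E$. The homomorphism $\prod_\sigma\lambda\circ\chi_\sigma$ has values in the kernel of $\wh T(\cO)\to\wh T(\cO/\varpi)$. Let $c$ be a cocycle representing its corestriction to $\Gamma$, for the action through $\rho_0$.

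Then $\rho_M=c\rho_0$ lifts $\bar\rho_M$. Its restriction to $\Gamma_E$ is crystalline, and its Hodge--Tate cocharacters are conjugates of $\lambda$ under $\rho_0(\Gamma)$. These are regular for $\wh G$, and all their weights on $\Lie\wh U_P$ are positive.

\emph{Step 2: the unipotent part.} Put $k=\dim Z_M$ and $u=\dim\wh U_P$. Let $R_0=\cO[[t_1,\dots,t_k]]$ carry the universal residually trivial unramified twist of $\rho_M$ by $Z_M$. Let $R$ be the $R_0$-algebra classifying lifts of $\bar\rho$ to $\LL P$ with this Levi part.

By the usual obstruction theory, $R$ has a presentation over $R_0$ with $\dim Z^1(\Gamma,\Lie\wh U_P)$ variables and $\dim H^2(\Gamma,\Lie\wh U_P)$ relations. By the Euler characteristic formula,
$$\dim R\ge1+k+(d+1)u .$$

On the other hand, let $Z_M\to\fX_{\LL M}$ be the family of unramified twists of $\bar\rho_M$. Its nonempty fibres have dimension $k$, by Lemma \ref{lem:ell}(2) and by Lemma \ref{lem:torus}(1) applied to $\wh M^{\rm ab}$. The stack $\mathcal Y=Z_M\times_{\fX_{\LL M}}\fX_{\LL P}$ is algebraic of finite type by Lemma \ref{lem:ft}(2), and $\dim\mathcal Y\le k+du$ by \eqref{eq:dimell}. Applying \eqref{eq:versal} with $\wh H=\wh U_P$ gives
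$$\dim R/\varpi\le k+(d+1)u .$$
So $\varpi$ is not nilpotent in $R$. After enlarging $\cO$, we obtain a lift $\rho:\Gamma\to\LL P(\cO)$ whose Levi part $\rho_M'$ is an unramified twist of $\rho_M$.

\emph{Step 3: the lift is de Rham.} If $V$ is a Hodge--Tate representation with positive weights, then $H^1(\Gamma,V\otimes_{\Q_p}B_{\rm dR}^+)=0$ by Tate's theorem. Apply this to the successive layers of $\wh U_P$. The cocycle comparing $\rho$ with $\rho_M'$ becomes a coboundary in $\wh U_P(B^+_{\rm dR}\otimes_{\Z_p}\cO)$. Hence $\rho$ is de Rham, with the Hodge type of $\rho_M'$.
\end{proof}

\begin{thm}\label{thm:equi}
Every irreducible component of $\cX_{\LL G}$ has dimension $dN$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:top}, it suffices to show that $\cX_{\LL G}$ has dimension at least $dN$ at every $\bFp$-point $\bar\rho$. The lift in Proposition \ref{prop:lift} is potentially semistable. Let $R$ be the reduced, $\cO$-flat, potentially semistable lifting ring of $\bar\rho$ with the Hodge type and inertial type of this lift. By \cite[Theorem A]{BG19}, which allows disconnected groups, this nonzero ring has dimension $1+\dim\wh G+dN$, since the Hodge type is regular.

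Choose a closed embedding $\LL G\subset\GL_n$ over $\cO$. By \cite[Proposition 4.8.10, Theorem 4.8.12]{EG23}, the map $\operatorname{Spf}R/\varpi\to\fX_{\GL_n}$ factors through the special fibre of a potentially semistable stack, which is a closed \emph{algebraic} substack of finite type. By Lemma \ref{lem:ft}(1), its preimage $\mathcal Z\subset\fX_{\LL G}$ is also closed, algebraic and of finite type. The ring classifying the lifts of $\bar\rho$ that lie in $\mathcal Z$ surjects onto $R/\varpi$. So \eqref{eq:versal} gives $\dim_{\bar\rho}\mathcal Z\ge dN$. Since $\mathcal Z_{\rm red}\subset\cX_{\LL G}$, we are done.
\end{proof}

Theorems \ref{thm:A} and \ref{thm:B} are now proved. We end by translating the labels to the side of $G$. Let $\mathbf T$ be a maximal torus of a Borel subgroup of the quasi-split inner form of $G$. If the derived group is simply connected, the simple coroots give subtori
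$$\mathbf T_J=\prod_{a\in J}\Res_{F_a/F}\mathbb G_m\subset\mathbf T\qquad(J\subset\Delta_F).$$

\begin{cor}\label{cor:serre}
Suppose that $G$ has simply connected derived group.

(1) There is a class $\tau_0$ with $J(\tau_0)=\Delta_F$. Its choice determines a bijection between the irreducible components of $\cX_{\LL G}$ and the pairs $(J,\xi)$, where $J\subset\Delta_F$ and $\xi$ is a smooth $\bFp^\times$-valued character of the maximal compact subgroup of $(\mathbf T/\mathbf T_J)(F)$.

(2) If $G$ is unramified, the components are in bijection with the Serre weights, that is, the irreducible $\bFp$-representations of $G(k_F)$.

(3) If $G$ is semisimple, the number of components is $\prod_{a\in\Delta_F}\#k_{F_a}$.
\end{cor}

\begin{proof}
(1) The local Langlands correspondence for tori identifies $H^1(\Gamma,\wh T(\bFp))$ with the smooth characters $\mathbf T(F)\to\bFp^\times$. The map $\tau\mapsto(\tau_a)_{a\in J}$ becomes restriction to $\mathbf T_J(F)$. It is surjective because $\bFp^\times$ is divisible, so $\tau_0$ exists.

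By Hilbert's Theorem 90, division by $\tau_0$ identifies $\{\tau:J\subset J(\tau)\}$ with the characters of $(\mathbf T/\mathbf T_J)(F)$. The twists by $Z_J$ are the characters trivial on the maximal compact subgroup.

(2) In this case $\xi$ is a character of $\mathbf T(k_F)$ trivial on $\mathbf T_J(k_F)$. Such pairs $(J,\xi)$ classify the irreducible $\bFp$-representations of $G(k_F)$ \cite{Cu70}.

(3) Here $\mathbf T=\mathbf T_{\Delta_F}$. For each $a$, we either put $a$ in $J$ or choose a character of $k_{F_a}^\times$.
\end{proof}

\begin{thebibliography}{L25A}

\bibitem[BF55]{BF55} R. Brauer and K. A. Fowler, \emph{On groups of even order}, Ann. of Math. 62 (1955), 565--583.

\bibitem[BG19]{BG19} R. Bellovin and T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019), 333--378.

\bibitem[BT71]{BT71} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I}, Invent. Math. 12 (1971), 95--104.

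\bibitem[Ca85]{Ca85} R. W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[Cu70]{Cu70} C. W. Curtis, \emph{Modular representations of finite groups with split $(B,N)$-pairs}, in Lecture Notes in Math. 131, Springer, 1970, 57--95.

\bibitem[EG23]{EG23} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.

\bibitem[GB25]{GB25} N. Gropper and O. Ben-Bassat, \emph{Arithmetic field theory via pro-$p$ duality groups}, arXiv:2504.19078.

\bibitem[KM90]{KM90} N. Kawanaka and H. Matsuyama, \emph{A twisted version of the Frobenius--Schur indicator and multiplicity-free permutation representations}, Hokkaido Math. J. 19 (1990), 495--508.

\bibitem[Kr99]{Kr99} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999), 495--536.

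\bibitem[L23]{L23} Z. Lin, \emph{A Deligne--Lusztig type correspondence for tame $p$-adic groups}, arXiv:2306.02093.

\bibitem[L23B]{L23B} Z. Lin, \emph{Moduli stacks of generalized $\varphi$-modules} (also circulated as \emph{The Emerton--Gee stacks for tame groups, I}), arXiv:2304.05317.

\bibitem[L25]{L25} Z. Lin, \emph{The topological Breuil--M\'ezard conjecture for classical groups}, arXiv:2508.19722.

\bibitem[L25A]{L25A} Z. Lin, \emph{Heisenberg varieties and the existence of de Rham lifts}, arXiv:2309.00761.

\bibitem[L26]{L26} Z. Lin, \emph{Algorithmic universal mod $p$ \'etale $(\varphi,\Gamma)$-modules}, arXiv:2608.01567.

\bibitem[Lu76]{Lu76} G. Lusztig, \emph{On the finiteness of the number of unipotent classes}, Invent. Math. 34 (1976), 201--213.

\bibitem[Lu84]{Lu84} G. Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. 75 (1984), 205--272.

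\bibitem[Mi24]{Mi24} Y. Min, \emph{Classicality of derived Emerton--Gee stack II: generalised reductive groups}, arXiv:2411.12661.

\bibitem[Sp82]{Sp82} N. Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Math. 946, Springer, 1982.

\bibitem[St65]{St65} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965), 49--80.

\bibitem[St68]{St68} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80, 1968.

\bibitem[Ya95]{Ya95} M. Yamagishi, \emph{On the number of Galois $p$-extensions of a local field}, Proc. Amer. Math. Soc. 123 (1995), 2373--2380.

\end{thebibliography}

\end{document}
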